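# Orbit counting in degenerate graphs beyond linear time: a dichotomy for all patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paul-Pena and Seshadhri characterized the patterns whose homomorphism orbit counts can be computed in near-linear time on graphs of bounded degeneracy. We extend their theorem to all polynomial running times. We define a width ow(H), equal to 1 exactly on their easy patterns, and count orbits in time O(n^{ow(H)+ε}). A recursively enumerable class of patterns is fixed-parameter tractable if its width is bounded, and #W[1]-hard otherwise. The same dichotomy holds for total counts, which settles a problem of Bressan and Roth. The main tool is a new inequality between hypergraph widths. It also shows that bounded submodular width suffices for exact fixed-parameter counting of CSP solutions.

## 1. Introduction

Let H be a connected graph with k ≥ 2 vertices, and let G be a graph with n vertices and degeneracy κ. For an orbit ψ of Aut(H) and v ∈ V(G), put

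Orb_ψ(v) = |{h ∈ Hom(H,G) : v ∈ h(ψ)}|.

*Orbit counting* asks for all these numbers. We use the word RAM. The letter f denotes computable functions, and logarithms are binary unless indicated.

### Previous results

Let LIPCO(H) be the maximum length of an induced cycle, or of an induced path whose ends lie in one orbit. Paul-Pena and Seshadhri [1] proved that, for bounded κ, orbit counting takes time O(n log n) if LIPCO(H) ≤ 5. Otherwise it has no near-linear algorithm under the Triangle Detection Conjecture. Later work treats linear or subquadratic time for other counts, host classes and queries [2, 3].

For general exponents the picture was incomplete even for total counts. Bressan [4] counts homomorphisms in time f(k,κ)n^{τ(H)} log n, where τ is the dag treewidth. Bressan and Roth [5] proved #W[1]-hardness for classes with arbitrarily large induced grid minors. Whether these are the only obstructions is their main open problem.

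A corresponding gap exists for constraint satisfaction problems (CSPs) of unbounded arity. Marx [6] proved that *deciding* a CSP is fixed-parameter tractable (FPT) for bounded submodular width subw. He also proved subw = O(adw⁴), where adw is adaptive width. Exact *counting* was known for bounded fractional hypertree width fhw, and more generally for bounded #subw [7]. Lanzinger [8] proved W[1]-hardness for unbounded subw. He settled the counting question for bounded incidence degeneracy or bounded primal independence number, and records the general case as open.

### New results

The *orbit width* ow(H) ≥ 1 is defined in Section 2. An *(r,ℓ)-system* is a set of r constraints on Boolean variables, each given by a truth table on at most ℓ variables, in which every variable occurs.

**Theorem 1.** There is an absolute constant c > 0 such that the following holds for every H. Write ow = ow(H) and ow* = c·ow/log(2ow).

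**(a)** For every ε > 0, orbit counting takes deterministic time f(k,κ,ε)·n^{ow+ε}.

**(b)** If LIPCO(H) ≤ 5, then ow = 1 and the time is f(k,κ)·n. Otherwise ow ≥ 3/2.

**(c)** For r ≤ ow*, counting the solutions of an (r,ℓ)-system reduces in time f(k)2^{O(ℓ)} to 2^k instances of orbit counting, for any one orbit. The hosts have degeneracy less than k and at most f(k)2^{48ℓ} vertices.

**(d)** Fix an orbit ψ and consider the weighted counts P_v = Σ_{h: v∈h(ψ)} Π_u ξ_{u,h(u)}, for v ∈ V(G), as polynomials in the indeterminates ξ. They are jointly computed by a monotone arithmetic circuit of size f(k,κ,ε)n^{ow+1+ε}. For arbitrarily large hosts of degeneracy less than k, they require monotone circuits of size at least n^{ow*}.

**Theorem 2 (dichotomy).** Let 𝒞 be a recursively enumerable class of connected patterns, and take k+κ as the parameter. Orbit counting for 𝒞 is FPT if ow is bounded on 𝒞, and #W[1]-hard otherwise. The same holds for total homomorphism counts.

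Neither previously studied parameter describes this boundary.

**Theorem 3.** There is a class of unbounded orbit width that excludes the 12×12 grid as an induced minor. There is a class of bounded orbit width and unbounded dag treewidth.

These results rest on a theorem about two hypergraph parameters, the *degree width* dw and the *routing width* φ.

**Theorem 4.** There is an absolute constant C such that every connected hypergraph satisfies

φ/4 ≤ adw ≤ subw ≤ #subw ≤ dw ≤ Cφ log(2φ).

A CSP with k variables and tables of size at most N can be counted in time f(k,ε)N^{dw+ε}, and hence in time f(k)N^{O(adw·log(2adw))}. For a recursively enumerable class of hypergraphs, counting is FPT if subw is bounded, and #W[1]-hard otherwise.

In particular, Marx's quartic bound improves to subw = O(adw·log(2adw)).

We do not determine exact exponents: a logarithmic factor remains between our upper and lower bounds. Under the Exponential Time Hypothesis, Theorem 1(c) applied to sparse 3-CNFs forces exponent Ω(ow/log(2ow)) for every deterministic algorithm. That hypothesis has recently been challenged (see [8]), and none of our theorems assumes it.

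**Sources of ideas.** Reachability hypergraphs and their encoding in sparse hosts come from Bressan, Lanzinger and Roth [9]. Splitting tables by degree is standard [6, 7, 10]; the new point is the bound on the width it achieves. Our cost function and our ordering of vertices by scale adapt Marx's treatment of submodular separators [6]. We observe that this treatment needs only degrees inside individual input tables, so it is compatible with exact counting. We combine it with region growing [11], in the edge-cover form of [12]; see also [8]. Section 5 builds on the embedding method of [6] and the digit splitting of [8].

## 2. Definitions

### Hypergraphs

A hypergraph ℋ = (V,E) is finite, and its edges are nonempty and cover V. Distinct vertices are *adjacent* if they share an edge. Paths, cliques and components refer to this adjacency, and ℋ is assumed connected. We write Γ(X) for the neighbours of X outside X.

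A single vertex counts as a path. Every walk contains an induced path with the same ends, and an induced path meets each clique at most twice.

A *tree decomposition* is a tree of bags such that each edge lies in a bag and the bags containing any given vertex form a subtree. We use two standard facts:

- Every clique lies in a bag.
- For any nonnegative vertex weights, some bag B is *balanced*: each component of ℋ−B has at most half the total weight.

For a set function b, the *b-width* is the minimum, over tree decompositions, of the maximum value of b on a bag. The known widths are as follows.

- fhw is the ρ*-width, where ρ* is the fractional edge cover number.
- adw is the supremum of the ν-width over vertex weights ν ≥ 0 with ν(e) ≤ 1 for all e ∈ E.
- subw is the supremum of the b-width over monotone submodular b with b(∅) = 0 and b(e) ≤ 1 for all e ∈ E.
- #subw is defined like subw, but b(X∪Y)+b(X∩Y) ≤ b(X)+b(Y) is required only when X∩Y lies in an edge.

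Thus 1 ≤ adw ≤ subw ≤ #subw.

A *CSP on ℋ* lists, for each edge e, a table T_e of assignments to e. A solution is an assignment to V whose restriction to every e lies in T_e.

### Degree width

A *cost system* assigns a number δ(v|A) ≥ 0 to every vertex v and set A ⊆ V∖{v}, subject to two rules.

**(D1)** If A∩Γ(v) ⊆ B, then δ(v|B) ≤ δ(v|A).

**(D2)** For a sequence σ = (v₁,…,v_t) of distinct vertices, put ν_σ(v_i) = δ(v_i | {v₁,…,v_{i−1}}), and put ν_σ = 0 elsewhere. Then ν_σ(e) ≤ 1 for every σ and every edge e.

Define

cost(S) = min{ν_σ(V) : σ contains every vertex of S}.

The *degree width* dw(ℋ) is the supremum of the cost-width over all cost systems.

**Lemma 5.** The function cost is monotone and subadditive, and cost ≤ ρ*. Moreover, #subw ≤ dw ≤ fhw.

*Proof.* Monotonicity is clear. For subadditivity, concatenate two sequences, delete repetitions, and use (D1). If y is a fractional edge cover of S and σ orders S, then ν_σ(V) ≤ Σ_e y_e ν_σ(e) ≤ Σ_e y_e. Hence cost ≤ ρ* and dw ≤ fhw.

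Given b as in the definition of #subw, put

δ(v|A) = min_{e∋v} [b((A∩e)∪{v}) − b(A∩e)].

Submodularity inside edges gives (D1), and telescoping inside e gives (D2). The sets A and (A∩e)∪{v} intersect inside e, so b(A∪{v}) − b(A) ≤ δ(v|A). Summing along a sequence gives b ≤ cost. ∎

### Routing width

A *routing* is a random path P whose first and last vertices are independent and identically distributed. Its *congestion* is max_e Pr[P meets e]. The minimum congestion is attained by compactness and lies in [1/|E|, 1]. Its reciprocal is the *routing width* φ(ℋ).

**Lemma 6.** φ ≤ 4·adw.

*Proof.* Take an optimal routing by induced paths, with end distribution λ. The weights ν(v) = (φ/2)Pr[v ∈ P] satisfy ν(e) ≤ 1. Any tree decomposition has a bag B balanced for λ. The two ends lie in one component of ℋ−B with probability at most 1/2. So P meets B with probability at least 1/2, and ν(B) ≥ φ/4. ∎

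### Orbit width

Let D be an acyclic orientation of a connected graph F. Let R_D(u) be the set of vertices reachable from u, including u. The *reachability hypergraph* ℛ(D) has vertex set V(F) and one edge R_D(s) for each source s. Put

w(F) = max_D dw(ℛ(D)).

For a nonempty independent set S contained in an orbit of H, let H_S be the simple graph obtained by merging S into one vertex z_S. Define

ow(H) = max_S w(H_S).

## 3. The counting algorithm

**Proposition 7.** Consider a CSP on ℋ with k variables and tables of size at most N, where N ≥ 2. In time f(k,ε)N^{dw(ℋ)+ε} one can count its solutions, and also, for every variable and value, the solutions using that value.

*Proof.* We may assume that 1/ε is an integer and that all tables are nonempty. Put η = ε/k.

*Splitting the tables.* Let T be a nonempty table on e, and let π_A denote projection to A. For A ⊆ e and v ∈ e∖A, let deg_T(v|A) be the maximum number of extensions of a member of π_A T to a member of π_{A∪{v}}T. This number cannot increase when A grows or T shrinks. Call T *uniform* if, for all A and v,

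deg_T(v|A) ≤ N^η · |π_{A∪{v}}T| / |π_A T|.  (1)

Suppose (1) fails for A and v. Call a member of π_A T *heavy* if it has more than N^{η/2}|π_{A∪{v}}T|/|π_A T| extensions. Split the rows of T according to whether their projection is heavy. In the heavy part, |π_A T| drops by a factor of at least N^{η/2}. In the other part, deg_T(v|A) drops by at least that factor.

The potential

Σ_A log_N |π_A T| + Σ_{A,v} log_N deg_T(v|A)

lies in [0, (k+1)2^k], and it drops by at least η/2 in both parts. Repeated splitting therefore partitions each table into at most f(k,ε) uniform tables.

Choosing one part for each edge gives boundedly many CSPs on the same hypergraph. Their solution sets partition the original solution set. It suffices to treat one of them.

*Choosing a decomposition.* Put

δ(v|A) = (1+ε)^{−1} min_{e∋v} log_N deg_{T_e}(v | A∩e).

If A∩Γ(v) ⊆ B, then A∩e ⊆ B∩e for each e ∋ v, which gives (D1). Along any sequence of distinct vertices of e, the product of the bounds (1) telescopes to at most N^{kη}|T_e| ≤ N^{1+ε}. This gives (D2).

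Search all tree decompositions with at most k nodes for one of minimum cost-width. All its bags have cost at most dw.

*Building bag tables.* For a bag B, take a sequence v₁,…,v_t attaining cost(B). For i = 1,…,t, list the assignments to {v₁,…,v_i} that are consistent with the corresponding projection of every table. At step i, each assignment has at most N^{(1+ε)δ(v_i|{v₁,…,v_{i−1}})} candidate extensions. They are found by lookup in the table attaining the minimum.

Project the last list to B, obtaining a table T_B. This takes time f(k,ε)N^{(1+ε)dw} log N. Every solution restricts to a row of T_B, and every row satisfies all constraints whose edge lies in B. So the bag tables define exactly the same solutions as the CSP.

*Counting.* Apply the usual dynamic program on the rooted tree. The value of a row is the product, over the children, of the sum of the values of the compatible child rows. Compatible rows are grouped by sorting. Rooting at a bag containing u gives the count for each value of u.

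Since 1 ≤ dw ≤ k, rescaling ε gives the stated time. ∎

## 4. Degree width is nearly bounded by routing width

Fix ℋ and a cost system δ. We construct a tree decomposition whose bags have cost O(φ log(2φ)).

### 4.1 Fractional separators

**Lemma 8.** Let λ be a distribution on V, and let m be a nonnegative weighting of paths with total weight at least 3/4. Suppose the total weight m(u,v) of the paths from u to v is at most λ(u)λ(v) for all u and v. Then some edge meets paths of total weight at least 1/(24φ).

*Proof.* On the support of λ, put b(u,v) = m(u,v)/(λ(u)λ(v)) ∈ [0,1]. Let

U = {u : Σ_z λ(z)b(u,z) ≥ 2/3}.

Markov's inequality gives λ(U) ≥ 1/4. For u,u′ ∈ U we have Σ_z λ(z)b(u,z)b(u′,z) ≥ 1/3, because bb′ ≥ b+b′−1 for b,b′ ∈ [0,1].

Draw u and u′ independently from λ conditioned on U. Draw z with probability proportional to λ(z)b(u,z)b(u′,z). Then draw a u–z path and a u′–z path, each with probability proportional to m. A given u–z path Q is chosen as the first path with probability at most

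4λ(u) · 3λ(z)b(u,z) · m(Q)/m(u,z) = 12m(Q).

The same bound holds for the second path. Their union contains a u–u′ path. This is a routing whose congestion is at most 24 times the largest m-weight meeting an edge. Its congestion is also at least 1/φ. ∎

Given edge weights y, write

vol(X) = Σ_{e: e∩X≠∅} y_e and x_v = vol({v}).

Every path P satisfies vol(P) ≤ x(P). An induced path also satisfies x(P) ≤ 2vol(P).

**Lemma 9.** For each distribution λ there are positive edge weights y, of total Y = 25φ, with the following property. Every set U with λ(U) ≥ 7/8 contains vertices u and v, possibly equal, such that all u–v paths have volume at least 1.

*Proof.* Consider a finite zero-sum game. The maximizer picks an edge e. The minimizer picks a set U with λ(U) ≥ 7/8 and a u–v path Q_{uv} for each (u,v) ∈ U². The payoff is

Σ_{u,v∈U} λ(u)λ(v)·1[Q_{uv} meets e].

Since (7/8)² > 3/4, any mixed strategy of the minimizer gives a weighting as in Lemma 8. By the minimax theorem, the maximizer has a mixed strategy guaranteeing 1/(24φ).

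Multiply this strategy by 24φ and add φ/|E| to each edge. Then Σ λ(u)λ(v)vol(Q_{uv}) ≥ 1 for all choices of U and paths. Choosing paths of minimum volume proves the claim. ∎

### 4.2 Rounding

The next lemma is the step that avoids any loss depending on the size of ℋ.

**Lemma 10.** Let y be positive and X ⊆ V. Suppose g: X → ℝ satisfies |g(u)−g(v)| ≤ max(x_u,x_v) for adjacent u,v ∈ X. Put S_t = {v ∈ X : |g(v)−t| ≤ x_v}. Then

∫_ℝ cost(S_t) dt ≤ 22·vol(X).

*Proof.* Let s_v be the integer power of 2 with x_v ≤ s_v < 2x_v, and put j_v = ⌊g(v)/s_v⌋. Let a_v = 5 if j_v is even and a_v = 4 if it is odd. Define

J_v = [(j_v − a_v)s_v, (j_v + 1 + a_v)s_v].

Then |J_v| ≤ 22x_v, and

[g(v)−4s_v, g(v)+4s_v] ⊆ J_v ⊆ [g(v)−6s_v, g(v)+6s_v].

Let σ order X by decreasing s_v. Among vertices with equal s_v, put those with even j_v first.

We claim that J_v ⊆ J_u whenever u is adjacent to v and precedes it. Note that |g(u)−g(v)| ≤ s_u.

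- If s_v ≤ s_u/2, every point of J_v is within s_u+6s_v ≤ 4s_u of g(u).
- If s_v = s_u, then |j_u−j_v| ≤ 1. Either the intervals coincide, or j_u is even and j_v is odd. In the latter case a_u = a_v+1, which gives the inclusion.

Thus S′_t = {v ∈ X : t ∈ J_v} contains S_t, and it contains all earlier neighbours of each of its members. Listing S′_t in the order σ and using (D1) gives cost(S_t) ≤ ν_σ(S′_t). By (D2),

∫ cost(S_t) dt ≤ 22 Σ_v ν_σ(v)x_v = 22 Σ_e y_e ν_σ(e) ≤ 22·vol(X). ∎

**Lemma 11.** There is a number L = O(φ log(2φ)) with the following property. For all vertex weights μ ≥ 0, there is a set S with cost(S) ≤ L such that every component of ℋ−S has weight at most (7/8)μ(V).

*Proof.* If μ = 0, take S = ∅. Otherwise apply Lemma 9 to λ = μ/μ(V). Let q be the least integer with q ≥ 4 and 2^q > 16qY. Then q = O(log Y). Put θ = 1/(8q).

Start with S = {v : x_v > θ}. The weights y/θ cover this set, so its cost is at most Y/θ. Put V′ = V∖S, and repeat the following step until V′ is empty.

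Pick z ∈ V′, and let Z be its component within V′. For v ∈ Z, let g(v) be the least value of x(P) over z–v paths P in Z. Adjacent vertices of Z satisfy g(v) ≤ g(u)+x_v. Write B(t) = {v ∈ Z : g(v) ≤ t} and B_i = B(3iθ).

*Case 1: g < 1/2 throughout Z.* Declare Z a cluster and remove it from V′.

*Case 2: some vertex has g ≥ 1/2.* A shortest path to that vertex is induced, and it has a prefix of x-length in (θ, 2θ]. So vol(B₁) ≥ θ/2. Also vol(B_{q+1}) ≤ Y < 2^q·θ/2. Hence some i ∈ {1,…,q} satisfies vol(B_{i+1}) ≤ 2vol(B_i).

Apply Lemma 10 with X = B_{i+1}. It gives t ∈ [(3i+1)θ, (3i+2)θ] with

cost(S_t) ≤ 44·vol(B_i)/θ.

Add S_t to S, declare B(t)∖S_t a cluster, and remove B(t)∪S_t from V′.

*Analysis.* In Case 2, any neighbour v ∈ Z∖B(t) of B(t) satisfies t < g(v) ≤ t+x_v ≤ 3(i+1)θ, so it lies in S_t. Therefore distinct clusters are nonadjacent, and each component of ℋ−S lies in a cluster.

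Every cluster has g < 1/2, since (3q+2)θ < 1/2. Any two of its vertices are thus joined by a path of volume less than 1. By Lemma 9, its λ-weight is less than 7/8.

Finally, an edge meeting B_i has all its vertices from V′ inside B((3i+1)θ) ⊆ B(t). These are removed, so the edge contributes to no later step. The volumes vol(B_i) used above therefore sum to at most Y. Subadditivity gives cost(S) ≤ 45Y/θ, so we may take L = 360qY. ∎

### 4.3 The decomposition

**Proposition 12.** dw ≤ 9L+8.

*Proof.* Put K = 8L+7. We prove the following by induction on |U|.

> If U is nonempty and connected and cost(Γ(U)) ≤ K, then the adjacency graph on U∪Γ(U) has a tree decomposition in which some bag contains Γ(U) and all bags have cost at most K+L+1.

The case U = V proves the proposition, since edges are cliques.

Pick v ∈ U and put W = Γ(U)∪{v}. Then cost(W) ≤ K+1. Let σ attain cost(W), and apply Lemma 11 to μ = ν_σ to obtain S.

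Let Z be a component of ℋ−S. Take an optimal sequence for S, and append, in their original order, the vertices of σ that lie in Z and are not yet listed. Every neighbour of an appended vertex u lies in Z∪S. So every neighbour that preceded u in σ still precedes it. By (D1), u contributes at most μ(u). Hence

cost(S∪(W∩Z)) ≤ L + μ(Z) ≤ L + (7/8)(K+1) = K.  (2)

Take B = W∪(S∩U) as the root bag. Its cost is at most K+L+1. Each component U′ of U∖B is smaller than U and lies in some component Z of ℋ−S. Moreover,

Γ(U′) ⊆ B∩(Z∪S) ⊆ S∪(W∩Z).

By (2), the induction hypothesis applies to U′. Attach each resulting decomposition to B at a bag containing Γ(U′). ∎

Lemmas 5 and 6 and Propositions 7 and 12 prove all of Theorem 4 except hardness.

## 5. Large routing width gives hardness

A *linkage of order r* consists of edges e₁,…,e_r, not necessarily distinct, and a random tuple of paths (W₁,…,W_r) such that:

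- W_i starts in e_i;
- all r paths end at the same random vertex;
- Σ_i Pr[W_i meets e] ≤ 48 for every edge e.

For fixed e₁,…,e_r, these conditions form a finite rational linear program. We can therefore decide whether a linkage exists and, if so, find one with rational probabilities.

**Lemma 13.** A linkage of order r exists for every positive integer r ≤ 6φ.

*Proof.* Let m₀ be the path distribution of an optimal routing, with end distribution λ. Put p = 1/(24φ).

Construct weightings m₁,…,m_r in turn. At step i, the remainder m₀−m₁−…−m_{i−1} has total weight 1−(i−1)p ≥ 3/4. By Lemma 8, it contains a subweighting m_i of total weight p whose paths all meet some edge e_i.

Draw z from λ. Independently draw P_i from m_i/p, and let u_i be its first vertex. Draw Q_i from m₀ conditioned on having ends (u_i,z). Then P_i∪Q_i contains a path W_i from e_i to z.

For every path Q we have Σ_i Pr[P_i = Q] ≤ m₀(Q)/p. In particular Σ_i Pr[u_i = u] ≤ λ(u)/p, which gives Σ_i Pr[Q_i = Q] ≤ m₀(Q)/p. Hence Σ_i Pr[W_i meets e] ≤ 2/(pφ) = 48. ∎

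**Lemma 14.** Suppose ℋ has a linkage of order r. In time f(ℋ)2^{O(ℓ)}, any (r,ℓ)-system can be transformed into a CSP on ℋ with the same number of solutions and with tables of size at most f(ℋ)2^{48ℓ}.

*Proof.* Note that r ≤ 48|E|. Let the linkage have outcomes (W₁^o,…,W_r^o) with probabilities p_o.

The *type* of a Boolean variable is the set of constraints containing it. Distribute the variables among the outcomes so that a type with M variables gives at most ⌈p_o M⌉ of them to o. Each constraint then has at most p_o ℓ+2^r variables assigned to o.

If a variable is assigned to o, *store* it at every vertex of W_i^o, for every constraint i containing it. The vertices storing it form a connected set, because these paths have a common end.

Let X_v be the set of variables stored at v, and put X_e = ⋃_{v∈e} X_v. Then X_{e_i} contains all variables of constraint i, and

|X_e| ≤ Σ_{(i,o): W_i^o meets e} (p_o ℓ+2^r) ≤ 48ℓ+f(ℋ).

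The values of v are the Boolean assignments to X_v. For each assignment to X_e that satisfies all constraints i with e_i = e, put the tuple of its restrictions into T_e.

In a solution of this CSP, adjacent vertices agree on their shared variables. By connectedness, the solution comes from a unique global Boolean assignment, and that assignment satisfies every constraint. Conversely, every satisfying assignment gives a solution. ∎

*End of the proof of Theorem 4.* Counting t-cliques is #W[1]-hard [13]. The ordered t-cliques of an n-vertex graph are the solutions of a system with r = t(t−1)/2 and ℓ = 2⌈log n⌉.

If subw is unbounded on the class, then so is φ. Enumerate the class until a member with a linkage of order r appears; one exists by Lemma 13. The time for this search depends only on t. Now apply Lemma 14. ∎

## 6. Orbit counting

### 6.1 Algorithms

*Proof of Theorem 1(a).* Adjacent vertices of H have different images. So inclusion–exclusion gives, as in [1],

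Orb_ψ(v) = Σ_S (−1)^{|S|+1} |{h ∈ Hom(H_S,G) : h(z_S) = v}|,  (3)

where S ranges over the nonempty independent subsets of ψ.

Orient G acyclically with outdegree at most κ, in linear time. The homomorphisms from H_S to G are partitioned by the acyclic orientation D that they induce on H_S.

For a source s of D, list the arc-preserving maps from D[R_D(s)] to G by choosing the image of s and following out-arcs. This takes time f(k,κ)n. These tables form a CSP on ℛ(D). Every arc of D lies in some R_D(s), so its solutions are exactly the homomorphisms inducing D. Apply Proposition 7 and then (3). ∎

*Proof of Theorem 1(b).* We use two known facts.

- LIPCO(H) ≤ 5 if and only if no H_S has an induced cycle of length at least 6 [1].
- If a graph has no such cycle, every acyclic orientation D has dag treewidth 1 [14, Theorem 4.1]. That is, ℛ(D) has a tree decomposition whose bags are edges.

If LIPCO(H) ≤ 5, these facts and Lemma 5 give ow = 1. The dynamic program can then run directly on the edge tables. Their rows are tuples of at most k vertex numbers, so radix sort performs all grouping in deterministic time f(k,κ)n.

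Otherwise, take an induced cycle of length at least 6 in some H_S, and three pairwise nonadjacent vertices on it. They divide the cycle into three paths. Orient each path away from one of its inner vertices. Extend this to an acyclic orientation D in which no arc enters the cycle.

Each pair of the three vertices lies in an edge of ℛ(D), but no edge contains all three. They form a clique, so they share a bag in every decomposition. Giving each of them weight 1/2 shows that dw ≥ adw ≥ 3/2. ∎

### 6.2 Hardness

**Lemma 15.** w(H) ≤ ow(H) ≤ w(H)+1.

*Proof.* Singleton sets S give the first inequality.

For the second, let D be an acyclic orientation of H_S, and let δ be a cost system on ℛ(D). Put Z = R_D(z_S) and X = V(H_S)∖Z. Then H_S[X] = H[X]. Let D′ be an acyclic orientation of H that agrees with D on X and puts X before all other vertices.

No arc enters X in either orientation. So the edges of ℛ(D) and of ℛ(D′) have the same nonempty intersections with X. It follows that

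δ′(v|A) = δ(v|A∩X) for v ∈ X, and δ′(v|A) = 0 otherwise,

defines a cost system on ℛ(D′), with cost_δ(B∩X) ≤ cost_{δ′}(B) for all B.

Take an optimal decomposition for δ′ and replace each bag B by (B∩X)∪Z. The result is a tree decomposition of ℛ(D). Since Z lies in an edge, every new bag has cost at most w(H)+1. ∎

Fix an orientation D of H attaining w = w(H), and write φ = φ(ℛ(D)). Theorem 4 gives w ≤ Cφ log(2φ) and φ ≤ 4w. Lemma 15 gives ow/2 ≤ w ≤ ow. Therefore

φ = Ω(ow/log(2ow)).  (4)

**Lemma 16.** Let D be any acyclic orientation of H. Counting the solutions of a CSP on ℛ(D) with tables of size at most N reduces to 2^k instances of orbit counting, for any one orbit ψ. The hosts have at most k²N vertices and degeneracy less than k. The same holds with total counts in place of orbit counts.

*Proof.* Write R = R_D. The host G has a vertex (u,α) whenever α is the restriction to R(u) of a row of T_{R(s)}, for some source s reaching u. For every arc u→v, join (u,α) to (v,α|_{R(v)}). Directing these edges as in D gives an acyclic orientation with outdegree less than k. The colouring χ(u,α) = u is a homomorphism from G to H.

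A colour-preserving homomorphism u ↦ (u,α_u) satisfies α_v = α_u|_{R(v)} on every arc. Following directed paths, we see that all α_u are restrictions of the single assignment v ↦ α_v(v). For a source s, the assignment α_s is a row of its table. Conversely, every solution yields such a homomorphism. So colour-preserving homomorphisms correspond bijectively to solutions.

For X ⊆ V(H), let Z_X be the sum of Orb_ψ(v) over all vertices v of the host G[χ^{−1}(X)]. Equivalently, Z_X = Σ_h |h(ψ)|, summed over the homomorphisms into that host.

The alternating sum of the Z_X retains exactly those h for which χ∘h is onto. For these, χ∘h is an automorphism and h is injective. Each such h is uniquely a colour-preserving homomorphism composed with an automorphism. Hence

Σ_X (−1)^{k−|X|} Z_X = |ψ| · |Aut(H)| · (number of solutions).

For total counts, omit the factors |h(ψ)| and |ψ|. ∎

Theorem 1(c) follows from (4) and Lemmas 13, 14 and 16.

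*Proof of Theorem 2.* If ow is bounded, use the algorithm of Theorem 1(a) with ε = 1. It also gives total counts.

Otherwise, by (4) and Lemma 13, the reachability hypergraphs of members of 𝒞 have linkages of every order. Given t, search for one of order t(t−1)/2. Then reduce t-clique counting through Lemmas 14 and 16. Both k and κ are bounded by a computable function of t. ∎

For total counts, the dichotomy extends to disconnected patterns by taking the maximum width of a component. Counts multiply over components. For hardness, add to the host in Lemma 16 one copy of each other component, coloured by the identity, before taking the alternating sum.

### 6.3 Monotone circuits

A *DNNF* is an AND/OR circuit over literals and constants in which the inputs of each AND gate use disjoint sets of variables. We use the following theorem of Bova, Capelli, Mengel and Slivovsky [15]: for some c₀ > 0, there are 2-CNFs with arbitrarily large numbers M of clauses whose DNNFs all have size at least 2^{c₀M}.

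*Proof of Theorem 1(d).* Run the dynamic program of Proposition 7 symbolically, multiplying by ξ_{u,h(u)} at the highest bag containing u. This gives a monotone circuit of size f(k,κ,ε)n^{w(H)+ε} for Σ_h Π_u ξ_{u,h(u)}.

Split the terms of P_v according to the first vertex of ψ mapped to v. Each part is obtained from this circuit by setting some inputs to zero. This proves the upper bound.

For the lower bound, take D and φ as in (4), and let r = ⌊6φ⌋. If r is below any fixed absolute constant, then ow is bounded. In that case, for small c, disjoint copies of H suffice as hosts, since they require n inputs. So we may assume r > 100/c₀.

Split one of the formulas above into r groups of clauses. This gives an (r, 2⌈M/r⌉)-system. Lemmas 14 and 16 turn it into a coloured host G with O_H(2^{96M/r}) vertices. For large M, pad G with isolated vertices until n = ⌈2^{97M/r}⌉.

Suppose a monotone circuit of size s computes all P_v. Add up its outputs, and delete zero gates and unused gates. Every monomial of the result contains exactly one indeterminate ξ_{u,·} for each u. There is no cancellation, so the inputs of each product gate involve disjoint sets of pattern vertices.

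Give each Boolean variable one *owner* among the pattern vertices storing it. If v does not have colour u, replace ξ_{u,v} by false. Otherwise, replace it by the conjunction of the literals that v prescribes for the variables owned by u. Replace sums by OR, products by AND, and positive constants by true.

The result is a DNNF for the formula, of size O(s+knM). Since knM = o(2^{c₀M}), we get s ≥ n^{c₀r/100} for large M. Now apply (4). ∎

## 7. Proof of Theorem 3

### 7.1 Hard patterns without large induced grids

We use the construction of Pohoata and Davies [16]. For t ≥ 2, take t disjoint paths

b_{j,1}, s_{j,1}, b_{j,2}, …, s_{j,t−1}, b_{j,t}  (1 ≤ j ≤ t).

Add vertices a₁,…,a_t, and join a_i to b_{j,i} for every j. Call this graph H_t.

**The width is unbounded.** Direct all edges away from the s-vertices and towards the a-vertices. Every edge of the reachability hypergraph has five vertices. Since H_t has a K_{t,t} minor, every tree decomposition has a bag with at least t+1 vertices. The constant weight 1/5 shows that ow(H_t) ≥ (t+1)/5.

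**There is no large induced grid minor.** Let F be an induced subgraph of H_t. Let A₁,…,A_p be the closed neighbourhoods in F of its a-vertices, in index order, and put A₀ = A_{p+1} = ∅.

Form a path of bags A_i∪A_{i+1}, for 0 ≤ i ≤ p. Every component of F−⋃A_i is a path whose neighbours lie in one of these bags. Attach to that bag a path of bags, each consisting of that bag and at most two consecutive vertices of the component. This is a tree decomposition of F.

If F contracts to a grid, each A_i meets at most five branch sets, because grids have maximum degree four. The grid then has a tree decomposition with bags of size at most 12. The 12×12 grid has treewidth 12, so it is excluded.

### 7.2 Easy patterns of large dag treewidth

This construction adapts Marx's separation of adaptive width from fractional hypertree width [17]. The graph F_d has a vertex for each dyadic interval

I_{i,j} = [j2^{−i}, (j+1)2^{−i}), where 0 ≤ i ≤ d and 0 ≤ j < 2^i.

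Call i its *level*. Join every two nested intervals. For each pair I_{i,j}, I_{i,j′} with 1 ≤ j′−j ≤ 3, add a *connector* adjacent to just these two intervals. We say that I_{i,j} *owns* this connector.

**The dag treewidth is Ω(d).** Direct edges away from connectors and from smaller to larger intervals. Each edge of the reachability hypergraph consists of one connector and two chains of nested intervals.

A dag tree decomposition of width τ gives a tree decomposition whose bags are unions of at most τ edges. It therefore suffices to show that fhw = Ω(d).

In any tree decomposition, take a bag B that is balanced for the uniform weight on the level-d intervals. Put a = ρ*(B) ≥ 1. Then B contains at most a connectors, and at most 2a pairwise disjoint intervals.

Call a level *damaged* if B contains one of its connectors or two sibling intervals from it. If B contains sibling pairs at m ≥ 1 levels, the tree formed by its intervals and their ancestors has at least m branching nodes. Its leaves give at least m+1 disjoint intervals in B. So at most 3a levels are damaged.

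On an undamaged level i ≥ 1, the intervals outside B are connected through connectors, because any three consecutive intervals include two siblings. Their component contains at least a fraction

1 − 2a/2^i − 2a/2^d ≥ 1 − 4a/2^i

of the level-d intervals. Balance forces 2^i ≤ 8a. Hence d ≤ 3a+log(8a), and a = Ω(d).

**The orbit width is bounded.** Let D be any acyclic orientation of F_d. Take a routing in ℛ(D) with congestion γ and end distribution λ. We show that γ ≥ 1/25200. Theorem 4 and Lemma 15 then bound ow(F_d) by an absolute constant. We may assume γ ≤ 1/400.

Replace each step of the routed path by two directed paths from a common source. Each new vertex reaches an old one, so no new hyperedge is met. Now pass to an induced path P of F_d. Every clique of F_d lies in an edge of ℛ(D). So for each point of [0,1), the expected number of intervals on P containing that point is at most 2γ. Also λ(v) ≤ γ for every vertex v.

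For an interval J, let M(J) consist of its dyadic subintervals, including J, and the connectors they own. Choose J = I_{i,j} with λ(M(J)) ≥ 1/100 and with i as large as possible. Every interval J′ of level i then satisfies

λ(M(J′)) ≤ 2/100 + 4γ ≤ 3/100.

Let M* be the union of the sets M(I_{i,j′}) with |j′−j| ≤ 7. Then λ(M*) < 1/2. So with probability at least 1/200, the path P starts in M(J) and ends outside M*.

Let A be the union of the intervals I_{i,j′} with |j′−j| ≤ 4. Put Λ = Σ|I∩A|, summed over the intervals I on P. Integrating over A gives

𝔼Λ ≤ 2γ|A| ≤ 18γ|J|.

We claim that Λ ≥ |J|/7 on the event above. This is clear if an interval on P of level less than i meets A. Otherwise, each interval on P is contained in A or disjoint from it.

List these intervals along P as I₁, I₂, …. The first lies in some I_{i,j′} with j ≤ j′ ≤ j+3. The last is disjoint from A, since P would otherwise end in M*. Let I_s be the first one disjoint from A. It is at distance at least |J| from I₁. It is not nested with I_{s−1}, so the two share a connector.

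Enlarge each of I₁,…,I_{s−1} sevenfold about its centre. The union of the enlargements is connected and contains I₁ and I_s. Thus 7Λ ≥ |J|, as claimed.

It follows that |J|/1400 ≤ 18γ|J|, so γ ≥ 1/25200. ∎
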